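\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{slogan}[theorem]{Slogan}
\newtheorem{maintheorem}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Ct}{\widetilde{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
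\newcommand{\dv}{\mathrm{div}}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Division points on ramified covers of abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Mordell--Lang theorem for ramified covers of abelian varieties over function fields of characteristic zero. If the abelian variety has no isotrivial factor and $\Gamma$ is a subgroup of finite rank, then the points of $\Gamma$ which lift to a given ramified cover over the field generated by all of $\Gamma$ are not Zariski dense. For torsion points this is the function field form of a conjecture of Zannier. For finitely generated groups it is the geometric Bombieri--Lang theorem of Xie and Yuan. We deduce Hilbert irreducibility at division points. Over curves defined over $\Qb$, we also classify the covers for which the statement fails once arbitrary unramified extensions are allowed. The last section gives examples on the Legendre curve.
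\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Introduction}

Let $k$ be an algebraically closed field of characteristic zero and $K/k$ a finitely generated transcendental extension. We are interested in the points of a variety $Y$ with a finite morphism
$$\pi: Y \rightarrow A$$
to an abelian variety over $K$. Throughout, $A$ is \textbf{traceless}: no non-zero isogeny factor of $A_{\Kb}$ is defined over $k$. We call $\pi$ a \textbf{cover} if it is surjective and $Y$ is normal and geometrically irreducible. A cover is \textbf{ramified} if it is not \'etale, and then its branch locus $B \subset A$ is a divisor.

The Mordell conjecture has been extended to this setting in two directions:
\begin{itemize}
\item \textbf{Larger groups.} If $\pi$ is a closed immersion, the Mordell--Lang theorem describes $Y \cap \Gamma$ for any subgroup $\Gamma \subset A(\Kb)$ of finite rank \cite{Fal,McQ}. Such a group may contain all torsion points and all division points of $A(K)$.
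\item \textbf{More varieties.} If $\pi$ is any finite morphism, Xie and Yuan \cite{XY2} describe the points of $Y$ over a finite extension of $K$. This is a case of the geometric Bombieri--Lang conjecture.
\end{itemize}

Every point of $A(\Kb)$ lifts to a cover, so a statement combining the two must restrict the field of definition of the lift. For torsion points, the restriction was proposed by Zannier \cite[Section 2]{Zan}. Working over a number field $F$, he conjectured that a cover to which a Zariski dense set of torsion points lifts over $F(A_{\mathrm{tors}})$ must be an isogeny.

\begin{question}\label{Q1}
Does Zannier's conjecture hold over function fields?
\end{question}

\begin{question}\label{Q2}
Can torsion points be replaced by an arbitrary group of finite rank, so as to include the theorem of Xie and Yuan?
\end{question}

The field $K(\Gamma)$ is unramified away from a divisor in a model of $K$. The obvious way to obstruct a lift is therefore to show that its field of definition ramifies somewhere else.

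\begin{question}\label{Q3}
For which covers does ramification alone obstruct the lifts?
\end{question}

We answer all three questions, the last one over curves defined over $\Qb$. The argument can be summarised as follows.

\begin{slogan}
Points of $\Gamma$ are leaves of a finite dimensional family of foliations on a model of $A$. Given a dense sequence of points which lift, there are three possibilities for the limiting foliation.
\begin{enumerate}
\item It is vertical. Then a fibre of $Y$ has too many entire curves (Proposition \ref{bounded}).
\item It crosses the branch divisor. Then the lifts ramify (Lemma \ref{tangent}).
\item It preserves the branch divisor. Then the lifts may be unramified, but two unipotent monodromy elements show that they are not defined over $K(\Gamma)$ (Theorem \ref{curve theorem}).
\end{enumerate}
\end{slogan}

\subsection{Main results}

A \textbf{division field} over $K$ is a field $K'(\Gamma')$, where $K'/K$ is finite and $\Gamma' \subset A'(\Kb)$ is a finite rank subgroup of some abelian variety $A'/K'$. The basic example is $K(\Gamma)$. A \textbf{coset} is a translate of an abelian subvariety, and a \textbf{torsion coset} is a translate by a torsion point. Our first result answers Questions \ref{Q1} and \ref{Q2}.

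\begin{maintheorem}[= Theorem \ref{general theorem}]\label{main 1}
Let $A/K$ be traceless, $\pi: Y \rightarrow A$ a ramified cover, $\Gamma \subset A(\Kb)$ a subgroup of finite rank and $L$ a division field. Then
$$\Gamma \cap \pi(Y(L))$$
is contained in a finite union of proper cosets.
\end{maintheorem}

It has the following consequences.

\begin{maintheorem}[= Corollary \ref{structure} + Corollary \ref{hilbert}]\label{main 2}
Let $A$, $\Gamma$ and $L$ be as above.
\begin{enumerate}
\item Let $\pi: Y \rightarrow A$ be any finite morphism. The normalisation of each irreducible component of the Zariski closure of $Y(L) \cap \pi^{-1}(\Gamma)$ in $Y_{\Kb}$ is an abelian variety, possibly a point.
\item Let $\pi$ be a cover whose pullback under $[m]$ is geometrically irreducible for all $m \geq 1$, and suppose $\Gamma \subset A(L)$. Then $\pi^{-1}(x)$ is irreducible over $L$ for all $x \in \Gamma$ outside a finite union of proper cosets.
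\end{enumerate}
\end{maintheorem}

For a smooth curve $C$ with function field $K$, write $K_C$ for the maximal algebraic extension of $K$ unramified over $C$. The answer to Question \ref{Q3} depends only on the branch divisor.

\begin{maintheorem}[= Theorem \ref{classification}]\label{main 3}
Let $K$ be the function field of a curve over $\Qb$, and let $\pi: Y \rightarrow A$ be a ramified cover of a traceless abelian variety. The following are equivalent.
\begin{enumerate}
\item For some smooth affine model $C$ of $K$ and some $\Gamma$ of finite rank, $\Gamma \cap \pi(Y(K_C))$ is Zariski dense.
\item Some translate of $B_{\Kb}$ is a union of torsion cosets.
\end{enumerate}
\end{maintheorem}

In particular, Theorem \ref{main 1} is false with $K_C$ in place of $L$, and cannot be proved by ramification alone.

\subsection{History of lifting results and future directions}

We list the closest earlier work, and the ideas that we borrow.
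\begin{itemize}
\item The analogue of Zannier's conjecture for tori is a theorem \cite{DZ,Zan}. For abelian varieties, \cite{CDJLZ} produces dense sets of rational points which do not lift. The paper \cite{BFP} obtains results of this kind over certain infinite extensions, including for elliptic curves over $\Q$ base changed to $\Q(A_{\mathrm{tors}})$. These results do not bound the set of points which do lift.

\item Gao \cite{Gao} extends the theorem of Xie--Yuan to arbitrary trace, and Javanpeykar \cite{Jav} applies the work of Xie--Yuan to Hilbert irreducibility. Both work over finitely generated extensions of $k$. Dolce and Tropeano \cite{DT} prove finiteness theorems over unramified \emph{abelian} extensions of function fields. Liu \cite{Liu} treats points close to a division group on \emph{subvarieties} of semi-abelian varieties.

\item The rescaling argument of Section \ref{large classes} is that of Xie--Yuan \cite{XY2}, applied here to multisections. Proposition \ref{equidistribution} adapts Zhang's equidistribution of almost division points \cite{Zh00} to a cover, by the variational method of \cite{SUZ}. Tangencies with the Betti foliation on elliptic surfaces are studied in \cite{CDMZ,UU}, and its invariant subvarieties in \cite{CGHX}.

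\item Section \ref{division} is a non-congruence theorem. Unipotent elements are used to construct non-congruence Veech groups in \cite{HL,Sch}, by a different argument. Ours combines the multiplicity argument of Sarnak--Xue \cite{SX} with a passage to weak limits in the style of compensated compactness \cite{Tar}.
\end{itemize}

We do not treat number fields, where Theorem \ref{main 1} would include a case of the Bombieri--Lang conjecture. Nor do we treat non-zero trace, where constant covers have to be excluded (Example \ref{constant}). It would be interesting to combine our method with that of \cite{Gao} in the latter case.

\section{Lifts over unramified extensions}\label{unramified}

\subsection{Set up}\label{setup}

\subsubsection{Results from the literature}

For a subgroup $\Gamma_0$ of an abelian variety, $\Gamma_0^{\dv}$ denotes the group of geometric points with a non-zero multiple in $\Gamma_0$. We use the following theorems.

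\begin{enumerate}
\item[(F1)] \textbf{Lang--N\'eron} \cite{Con}. If $A/K$ is traceless then $A(K)$ is finitely generated.

\item[(F2)] \textbf{Mordell--Lang} \cite{Fal,McQ}. In characteristic zero, the Zariski closure of any subset of a finite rank subgroup of an abelian variety is a finite union of cosets.

\item[(F3)] \textbf{Specialisation} \cite{Mas89,Mas96}. Let $\cA \rightarrow S$ be an abelian scheme over a $\Qb$-variety and $\Gamma_0$ a finitely generated group of sections. There is a point $s \in S(\Qb)$ at which specialisation is injective on $\Gamma_0$ and bijective on geometric endomorphism rings. (For each condition, Masser confines the exceptional points of bounded degree and height at most $h$ to a hypersurface of degree polynomial in $h$. Hence both can be imposed at once.)

\item[(F4)] \textbf{Entire curves.} A cover of a complex abelian variety with ample branch divisor is of general type \cite[Theorem 13]{Kaw}. Its non-constant entire curves all lie in one proper Zariski closed subset \cite{Yam}; see also \cite[Theorem 4.1, Corollary 4.3]{XY1}.

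\item[(F5)] \textbf{Zhang's inequality} \cite[Theorem 1.10]{Zh95}. Let $\overline{\mathcal M}$ be an ample line bundle with a semipositive adelic metric on a projective variety of dimension $m$ over a number field. If no proper closed subset contains infinitely many terms of a sequence $w_n$ of algebraic points, then, in the absolute normalisation,
$$\liminf_n h_{\overline{\mathcal M}}(w_n) \geq \frac{\overline{\mathcal M}^{m+1}}{(m+1)\,\mathcal M^m}.$$
\end{enumerate}

\begin{lemma}\label{specialisation}
Let $\cA \rightarrow S$ and $\Gamma_0$ be as in (F3), with all geometric endomorphisms of the generic fibre defined over $S$. There is a point $s \in S(\Qb)$ such that specialisation along any place centred at $s$ sends Zariski dense subsets of $\Gamma_0^{\dv}$ to Zariski dense subsets of $\cA_s$.
\end{lemma}

\begin{proof}
Enlarge $\Gamma_0$ so that it is stable under endomorphisms, and take $s$ from (F3). Specialisation is injective on $\Gamma_0$ and on torsion, hence on $\Gamma_0^{\dv}$. Suppose that the image of $\Sigma \subset \Gamma_0^{\dv}$ is not dense. By (F2) it lies in finitely many proper cosets $x_j(s) + A_j$ with $x_j \in \Sigma$. Choose non-zero endomorphisms $\varphi_j$ of $\cA$ killing $A_j$. For every $x \in \Sigma$, some $\varphi_j(x - x_j)$ specialises to zero and is therefore zero. Thus $\Sigma$ is not dense.
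\end{proof}

\subsubsection{Models and conjugates}

Until Section \ref{general fields}, $K$ is the function field of a smooth affine curve $C$ over $\Qb \subset \C$, and $\pi: Y \rightarrow A$ is a cover of degree $d$.

\begin{convention}
We freely replace $K$ by a finite extension and shrink $C$. This only enlarges $K_C$. We may therefore assume that:
\begin{itemize}
\item $\Gamma = A(K)^{\dv}$, which has finite rank by (F1).
\item The endomorphisms of $A_{\Kb}$ and the components of $B_{\Kb}$ are defined over $K$.
\item $\pi$ extends to a finite morphism $\cY \rightarrow \cA$ from a normal variety to an abelian scheme over $C$, whose branch locus is the closure $\cB$ of $B$.
\item Each fibre $Y_t \rightarrow A_t$ is a cover with branch locus $B_t$.
\end{itemize}
\end{convention}

The \textbf{class} of $x \in \Gamma$ is its image $c(x)$ in the finite dimensional space $A(K)_{\R} := A(K) \otimes \R$, on which we fix a norm. The homomorphism $c$ has image $A(K)_{\Q}$, and its kernel is the torsion subgroup.

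Choose $t_0 \in C(\Qb)$ as in Lemma \ref{specialisation}. Choose a totally imaginary number field $F \subset \Qb$ over which we can define $C$, $t_0$, $\cY \rightarrow \cA$, the endomorphisms of $\cA$ and a finite index subgroup of $A(K)$. The word \textbf{conjugate} will always mean conjugate over $F(C)$. Conjugate points of $\Gamma$ have the same class.

Let $\Ct$ be the universal cover of $C(\C)$, with a base point above $t_0$ which we also call $t_0$. Embed $K_C$ in the field of meromorphic functions on $\Ct$. A point $y \in Y(K_C)$ then gives a holomorphic section $t \mapsto y(t)$ of the pullback $\cY_{\Ct}$. The group $\pi_1(C(\C),t_0)$ acts by analytic continuation and permutes the conjugates of $y$.

\begin{definition}
A sequence $y_n \in Y(K_C) \cap \pi^{-1}(\Gamma)$ is \textbf{generic} if, for every choice of conjugates $y_n'$, each proper Zariski closed subset of $Y_{t_0}$ contains $y_n'(t_0)$ for only finitely many $n$. We write $c_n := c(\pi(y_n))$.

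The \textbf{limit set} $\Lim(y_n) \subset \cY_{\Ct}$ is the closed set of points all of whose neighbourhoods meet a conjugate of $y_n$ for infinitely many $n$.
\end{definition}

Every Zariski dense subset of $Y(K_C) \cap \pi^{-1}(\Gamma)$ contains a generic sequence. Indeed, enumerate the proper closed subsets of $Y$ defined over $F(C)$, pick $y_n$ outside the first $n$ of them, and apply Lemma \ref{specialisation}. Conversely, a generic sequence is Zariski dense, because the closure in $\cY$ of a proper subvariety of $Y$ contains no fibre.

These notions also apply to the identity cover of $A$ and of its quotients, with the same $t_0$ and $F$. The image of a generic sequence in a quotient is generic.

\subsubsection{Foliations}

Put $\Lambda = H_1(A_{t_0},\Z)$ and $T = \Lambda_{\R}/\Lambda$. Real coordinates with respect to the periods give a real analytic trivialisation
$$\cA_{\Ct} \cong \Ct \times T.$$
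In it, a section $\gamma \in A(K)$ has the form $t \mapsto \gamma(t_0) + \beta_\gamma(t)$ for a unique real analytic map $\beta_\gamma: \Ct \rightarrow \Lambda_{\R}$ with $\beta_\gamma(t_0) = 0$. Extending linearly defines $\beta_c$ for all $c \in A(K)_{\R}$.

\begin{definition}
Let $\cF_c$ be the foliation of $\cA_{\Ct}$ whose leaves are the sections $t \mapsto b + \beta_c(t)$, for $b \in T$.
\end{definition}

Thus $\cF_0$ is the Betti foliation. The leaves of $\cF_c$ are holomorphic, since they are exponentials of constant real linear combinations of periods and logarithms of sections. Every $x \in \Gamma$ is a leaf of $\cF_{c(x)}$. We need one more known result.

\begin{enumerate}
\item[(F6)] \textbf{Non-degeneracy} \cite[Theorem 2.2]{XY2}. If $c \neq 0$ then $d\beta_c$ vanishes only on a set of measure zero.
\end{enumerate}

\subsubsection{Roadmap}

The proof of Theorem \ref{main 3} has three parts.

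\textbf{Step 1: Density.} If the classes $c_n$ converge, the conjugates of a generic sequence fill out $\cY_{\Ct}$. We need this on $Y$ rather than on $A$. If $\pi$ is not Galois, a lift could otherwise cross $\cB$ on unramified sheets only.

\textbf{Step 2: Boundedness.} If $B$ is ample, we use entire curves to show that the classes are bounded.

\textbf{Step 3: Invariance.} A limit $c$ of the classes gives a foliation tangent to $\cB$, and we classify the divisors with this property.

\subsection{Equidistribution}

\begin{proposition}\label{equidistribution}
Let $y_n$ be a generic sequence with $c_n \rightarrow c$.
\begin{enumerate}
\item As $y$ runs over the conjugates of $y_n$, the points $y(t_0)$ equidistribute for the normalised pullback $\mu$ to $Y_{t_0}(\C)$ of Haar measure.
\item $\Lim(y_n) = \cY_{\Ct}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The decomposition group of $t_0$ in $\Gal(K_C/F(C))$ surjects onto $\Gal(\Qb/F)$. The measures in (1) are therefore averages of uniform measures on $\Gal(\Qb/F)$-orbits. So it is enough to show that, for any choice of conjugates $y_n'$, the uniform measures $\mu_n$ on the orbits of $w_n = y_n'(t_0)$ converge to $\mu$.

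Let $\overline{\mathcal L}$ be a symmetric ample line bundle on $A_{t_0}$ with its canonical adelic metric, and let $\omega$ be its curvature form. Its height induces a quadratic form $\hat h_0$ on $A(K)_{\R}$ by specialisation. For $\gamma \in A(F(C))$ and $N \geq 1$, consider the adelic $\Q$-line bundle on $Y_{t_0}$ given by
$$\overline{\mathcal M} = N^{-2}\,\big(N\pi - \gamma(t_0)\big)^*\overline{\mathcal L}.$$
It is ample and semipositive, with curvature $\pi^*\omega$. Its top arithmetic self-intersection vanishes, because that of $\overline{\mathcal L}$ does. Furthermore
$$h_{\overline{\mathcal M}}(w_n) = \hat h_0\big(c_n - c(\gamma)/N\big).$$

Let $f$ be a smooth real function with compact support in the locus of $Y_{t_0}(\C)$ where $\pi$ is \'etale. Multiply the metric at the place $F \subset \C$ by $e^{-\lambda f}$. Since $\pi^*\omega$ is positive on the support of $f$, the metric stays semipositive for $0 < \lambda < \lambda_0(f)$. Put $\kappa = 2/[F:\Q]$. The height of $w_n$ changes by $\kappa\lambda\int f\,d\mu_n$, and (F5) gives
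$$\hat h_0\big(c - c(\gamma)/N\big) + \kappa\lambda \liminf_n \int f\,d\mu_n \ \geq\ \kappa\lambda\int f\,d\mu - O(\lambda^2).$$
The error term is an integral involving only $f$ and $\pi^*\omega$, so it does not depend on $\gamma$ or $N$. Let $c(\gamma)/N$ tend to $c$, divide by $\lambda$, and let $\lambda$ tend to $0$. Doing the same for $-f$ shows that $\int f\,d\mu_n \rightarrow \int f\,d\mu$. The \'etale locus has full measure, so (1) follows.

For (2), take $r \in \cY_{\Ct}$ above $t \in \Ct$. Suppose that the leaf of $\cF_c$ through $\pi(r)$ lies outside $\cB$ at both $t$ and $t_0$; such points $r$ are dense. This leaf meets $\cB$ in a discrete set, so it avoids $\cB$ along some path from $t_0$ to $t$. Lift the resulting path to $\cY_{\Ct}$ so that it ends at $r$, and let $r_0$ be its starting point. By (1) there are conjugates with $y_n'(t_0) \rightarrow r_0$. Since $c_n \rightarrow c$, the sections $\pi(y_n')$ converge to our leaf uniformly along the path. Continuity of path lifting gives $y_n'(t) \rightarrow r$.
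\end{proof}

\subsection{Large classes}\label{large classes}

Suppose that $x_n \in \Gamma$ have classes with $\|c_n\| \rightarrow \infty$ and $c_n/\|c_n\| \rightarrow c$, and that $x_n(t_n) \rightarrow p \in A_t$. The maps $\beta_{c_n/\|c_n\|}$ converge to $\beta_c$ locally uniformly, together with their derivatives. Hence, in a local coordinate about $t$,
\begin{equation}\label{rescaling}
x_n\big(t_n + z/\|c_n\|\big) \longrightarrow p + d\beta_c(t)\,z
\end{equation}
locally uniformly in $z \in \C$. The limit is a holomorphic map $\C \rightarrow A_t$, and is a translate of a one-parameter subgroup.

\begin{lemma}\label{zariski}
A generic sequence $x_n$ in $A$, or in a quotient of $A$, has a subsequence whose limit set is Zariski dense in the fibre over almost every $t \in \Ct$.
\end{lemma}

\begin{proof}
We use induction on the dimension of the quotient, which we denote by $A$. If the classes have a convergent subsequence, apply Proposition \ref{equidistribution}. Otherwise we may assume that $\|c_n\| \rightarrow \infty$ and $c_n/\|c_n\| \rightarrow c \neq 0$.

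Let $A^c \subset A$ be the smallest abelian subvariety such that $d\beta_c$ takes values in $H_1(A^c_{t_0},\R)$. It is non-zero by (F6). We claim that, for almost all $t$, the Zariski closure of the subgroup $z \mapsto d\beta_c(t)z$ contains $A^c_t$. If $t$ lies over a transcendental point of $C$ then $A_t$ is a geometric generic fibre, so this closure is the fibre of an abelian subvariety $A^* \subset A$. There are countably many $A^*$. If $A^*$ does not contain $A^c$, the condition that $d\beta_c(t)$ takes values in $H_1(A^*_{t_0},\R)$ defines a proper real analytic subset of $\Ct$. This proves the claim.

By induction, pass to a subsequence whose image in $A/A^c$ has the required property. Since $T$ is compact, $\Lim(x_n)$ surjects onto the limit set of this image. Applying \eqref{rescaling} to conjugates shows that the Zariski closure of $\Lim(x_n) \cap A_t$ is invariant under $A^c_t$ for almost all $t$. For almost all $t$ it also surjects onto $(A/A^c)_t$, and then it equals $A_t$.
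\end{proof}

\begin{proposition}\label{bounded}
If $B$ is ample, the classes of a generic sequence $y_n$ in $Y$ are bounded.
\end{proposition}

\begin{proof}
Otherwise, pass to a subsequence with $\|c_n\| \rightarrow \infty$ and $c_n/\|c_n\| \rightarrow c$, and such that $x_n = \pi(y_n)$ satisfies the conclusion of Lemma \ref{zariski}. Choose $t$ with $d\beta_c(t) \neq 0$ and $\Lim(x_n) \cap A_t$ Zariski dense. By (F4) there is a point $p \in \Lim(x_n) \cap A_t$ such that no non-constant entire curve in $Y_t$ meets $\pi^{-1}(p)$. After taking a subsequence and conjugates, $x_n(t_n) \rightarrow p$.

Consider the holomorphic maps $z \mapsto y_n(t_n + z/\|c_n\|)$. Their compositions with $\pi$ converge, by \eqref{rescaling}. As $\pi$ is finite, a connected set with small image under $\pi$ is itself small, uniformly over compact subsets of $\cA_{\Ct}$. Our maps are therefore locally equicontinuous. A subsequence converges to an entire curve in $Y_t$ lifting $z \mapsto p + d\beta_c(t)z$. This contradicts the choice of $p$.
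\end{proof}

\subsection{Invariant divisors}

\begin{lemma}\label{tangent}
Let $y_n$ be a generic sequence with $c_n \rightarrow c$. Then $\cF_c$ is tangent to $\cB$ at every smooth point.
\end{lemma}

\begin{proof}
By continuity it is enough to consider a general point $p$ of a component of $\cB$. There is a point $r$ above $p$ near which $\pi$ has the form
$$(w,z) \longmapsto (W,z) = (w^e,z), \qquad e \geq 2.$$
Suppose that the leaf $\phi$ of $\cF_c$ through $p$ is transverse to $\cB$ there. Choose a closed disc $\Delta \subset \Ct$ about the image of $p$ such that $\phi(\Delta)$ lies in this chart and $W \circ \phi$ has just one zero in $\Delta$, which is simple.

By Proposition \ref{equidistribution}, along a subsequence there are conjugates with $y_n'(t_n) \rightarrow r$. Then $\pi(y_n') \rightarrow \phi$ uniformly on $\Delta$, and for large $n$ the connected set $y_n'(\Delta)$ lies in the chart about $r$. By Hurwitz's theorem, $W \circ \pi(y_n')$ has exactly one zero in $\Delta$, counted with multiplicity. But this function is $(w \circ y_n')^e$, a contradiction.
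\end{proof}

\begin{lemma}\label{invariant}
Let $D \subset A$ be a geometrically irreducible divisor. Suppose that $\cF_c$ is tangent to its closure $\mathcal D$ at every smooth point. Then there are an elliptic curve $E$, a surjection $\ell: A \rightarrow E$ with connected kernel and a point $\delta \in E(K)$ such that
$$D = \ell^{-1}(\delta), \qquad \ell(c) = c(\delta).$$
\end{lemma}

\begin{proof}
The leaf through a smooth point of $\mathcal D$ lies in $\mathcal D$ locally, hence globally by analytic continuation. Taking closures, $\mathcal D$ is a union of leaves. So, as subsets of $T$,
\begin{equation}\label{translates}
D_t = D_{t_0} + \beta_c(t) \qquad \text{for all } t \in \Ct.
\end{equation}
Divide $A$ by the identity component of the stabiliser of $D$. This preserves \eqref{translates} and tracelessness, and makes $D$ ample. We show that now $\dim A = 1$.

Suppose that $\dim A \geq 2$. Let $j_t$ be the complex structure on $\Lambda_{\R}$ defined by $A_t$. Fix $t_1$ over a transcendental point, and regard $\Lambda_{\R}$ as a complex vector space via $j_{t_1}$. The divisor $D_{t_1}$ is irreducible and ample, so its Gauss map is dominant \cite[Proposition 4.4.2]{BL}. By \eqref{translates}, its tangent hyperplanes are stable under $j_t$. Hence all complex hyperplanes are stable under $j_t$, and so are all complex lines.

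Write $j_t w = \lambda(w) w$ with $\lambda(w) \in \C$. For linearly independent $w,w'$, additivity gives $\lambda(w) = \lambda(w + w') = \lambda(w')$. Thus $\lambda$ is constant and $j_t = \pm j_{t_1}$. By continuity $j_t = j_{t_1}$ for all $t$. The geometric generic fibre $A_{t_1}$ is then isomorphic to $A_{t_0}$, which is defined over $\Qb$. This contradicts tracelessness.

So $A$ is an elliptic curve and $D$ is a point $\delta$. Equation \eqref{translates} says that $\beta_\delta = \beta_c$, and (F6) gives $c = c(\delta)$.
\end{proof}

\subsection{Putting it all together}

\begin{proposition}\label{flat}
Suppose that $B$ is ample and $\Sigma \subset Y(K_C) \cap \pi^{-1}(\Gamma)$ is Zariski dense. There is a point $\gamma \in \Gamma$ such that $B - \gamma$ is a union of torsion cosets, and $\Sigma$ contains a Zariski dense sequence with $c_n \rightarrow c(\gamma)$.
\end{proposition}

\begin{proof}
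By Proposition \ref{bounded}, $\Sigma$ contains a generic sequence with $c_n \rightarrow c$. By Lemmas \ref{tangent} and \ref{invariant}, $B = \bigcup_j \ell_j^{-1}(\delta_j)$ with $\ell_j: A \rightarrow E_j$ and $\ell_j(c) = c(\delta_j)$. Since $B$ is ample, $(\ell_j): A \rightarrow \prod_j E_j$ has finite kernel. The induced map $A(K)_{\R} \rightarrow \prod_j E_j(K)_{\R}$ is injective and defined over $\Q$, and it sends $c$ to a rational vector. Hence $c = c(\gamma)$ for some $\gamma \in \Gamma$, and each $\delta_j - \ell_j(\gamma)$ is torsion.
\end{proof}

It remains to reduce to an ample branch divisor. Say that a cover has \textbf{dense unramified lifts} if $Y(L) \cap \pi^{-1}(\Gamma)$ is Zariski dense for some $\Gamma$ of finite rank and some field $L$ of the form $K_C$. Say that it has \textbf{dense division lifts} if the same holds for a division field $L$. Every division field lies in some $K_C$, so the second property implies the first.

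\begin{lemma}\label{reduction}
Let $Y \rightarrow A$ be a ramified cover with one of these two properties. After a finite extension of $K$, the following hold.
\begin{enumerate}
\item If $\varphi: A^\dagger \rightarrow A$ is an isogeny, some component $Y^\dagger$ of $Y \times_A A^\dagger$ is a cover of $A^\dagger$ with the same property. Its branch divisor maps onto $B$.
\item There are a cover $Y_1 \rightarrow A_1$ with the same property and with ample branch divisor $B_1$, and an isogeny $A_1 \times A_2 \rightarrow A$ mapping $B_1 \times A_2$ onto $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\varphi^{-1}(\Gamma)$ has finite rank, and we may enlarge $L$ within its class so that this group is defined over $L$. The given points then lift to $Y \times_A A^\dagger$, and one component receives a dense set. The map $Y^\dagger \rightarrow Y$ is \'etale and surjective, which gives the claim about branch divisors.

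For (2), let $A_2$ be the identity component of the stabiliser of $B$. If $A_2 = 0$ then $B$ is ample. Otherwise choose a complement $A_1$ and apply (1) to
$$A_1 \times A_2 \rightarrow A, \qquad (a_1,a_2) \mapsto a_1 + d!\,a_2.$$
The pullback is \'etale over $(A_1 \setminus B) \times A_2$. The geometric fundamental group of this variety is a product, and the second factor acts trivially because it acts through $d!$-th powers. Thus $Y^\dagger = Y_1 \times A_2$ for a ramified cover $Y_1 \rightarrow A_1$, which has the same property. We conclude by induction on the dimension.
\end{proof}

\begin{theorem}\label{classification}
A ramified cover of $A$ has dense unramified lifts if and only if some translate of $B_{\Kb}$ is a union of torsion cosets.
\end{theorem}

\begin{proof}
The forward direction is Lemma \ref{reduction} together with Proposition \ref{flat}. Conversely, extend $K$ and translate, so that $B$ is a union of torsion cosets. In characteristic zero, a torsion point outside a torsion coset stays outside it in every fibre. So if $x \notin B$ is torsion, the preimage in $\cY$ of its closure is \'etale over $C$, and $x$ lifts to $Y(K_C)$.
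\end{proof}

\section{Lifts over division fields}\label{division}

We now treat the covers left over by Theorem \ref{classification}. The property of a division field that we use is that its Galois group is a group of matrices over $\widehat{\Z}$.

\subsection{A compactness property of two unipotent elements}

\begin{proposition}\label{compactness}
Let $u,v \in \GL_m(\Z)$ be unipotent, and let $G$ be the closure in $\GL_m(\widehat{\Z})$ of the group they generate. Let $f_n, f_n' \in L^2(G)$ be real functions, left invariant under $u$ and $v$ respectively, which converge weakly to $f$ and $f'$. Then
$$\int_G f_n f_n' \longrightarrow \int_G f f'.$$
\end{proposition}

\begin{proof}
Let $U$ and $V$ be the closures of $\langle u\rangle$ and $\langle v\rangle$, and let $e_U,e_V$ be the orthogonal projections given by averaging over them. Since $\int f_nf_n' = \langle f_n, e_Ue_Vf_n'\rangle$, it is enough to show that $e_Ue_V$ is a compact operator.

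The images $U_p,V_p \subset \GL_m(\Z_p)$ are pro-$p$ groups. Hence $U = \prod U_p$ and $V = \prod V_p$, and so $G = \prod G_p$. An irreducible representation of $G$ has the form $\rho = \bigotimes \rho_p$, with almost all factors trivial. If $a(\rho)$ denotes the norm of $e_Ue_V$ on $\rho$, then $a(\rho) = \prod a(\rho_p)$ and each factor is at most $1$. By the Peter--Weyl theorem it suffices to prove the following: for each $\epsilon > 0$, only finitely many pairs $(p,\rho_p)$ with $\rho_p$ non-trivial satisfy $a(\rho_p) > \epsilon$.

Let $\mathbf G$ be the Zariski closure of $\langle u,v\rangle$. It is generated by the one-parameter groups through $u$ and $v$. Hence for some $j$ the polynomial map
$$\Psi: \mathbb A^{2j+1} \rightarrow \mathbf G, \qquad (a_0,b_1,a_1,\dots,b_j,a_j) \mapsto u^{a_0}v^{b_1}u^{a_1}\cdots v^{b_j}u^{a_j}$$
is dominant. It is smooth outside a hypersurface $\{\Phi = 0\}$. Let $\nu_p$ be the measure on $G_p$ obtained by pushing forward Haar measure on $\Z_p^{2j+1}$. It acts as $(e_{U_p}e_{V_p}e_{U_p})^j$, so
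\begin{equation}\label{norm}
\|\rho_p(\nu_p)\| = a(\rho_p)^{2j}.
\end{equation}

First fix $p$. The map $\Psi$ is a submersion almost everywhere on $\Z_p^{2j+1}$. So $G_p$ is open in $\mathbf G(\Q_p)$, and $\nu_p$ is absolutely continuous. By the Riemann--Lebesgue lemma and \eqref{norm}, only finitely many $\rho_p$ satisfy $a(\rho_p) > \epsilon$.

Now let $p$ be large, so that $\mathbf G$ is smooth over $\Z_p$ and $\Psi$ is smooth where $\Phi$ is a unit. The residue classes on which $\Phi$ vanishes modulo $p$ have total mass $O(1/p)$. By Hensel's lemma, each of the other classes is pushed forward to a uniform measure on a residue class of $\mathbf G(\Z_p)$. The fibres of $\Psi$ modulo $p$ in $\{\Phi \neq 0\}$ have bounded degree, so they have $O(p^{2j+1-\dim \mathbf G})$ rational points. Also $|\mathbf G(\mathbb F_p)| = O(p^{\dim \mathbf G})$. This part of $\nu_p$ therefore has density $O(1)$ with respect to the Haar probability measure of $\mathbf G(\Z_p)$, and a fortiori with respect to that of $G_p$. The Plancherel formula gives
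$$a(\rho_p)^{2j} \leq O(1/p) + O\big((\dim \rho_p)^{-1/2}\big),$$
with constants independent of $p$.

So if $p$ is large and $a(\rho_p) > \epsilon$, the dimension of $\rho_p$ is bounded. By Jordan's theorem, the finite group $\rho_p(G_p)$ has a normal abelian subgroup of bounded index. Once $p$ exceeds this bound, the subgroup contains the $p$-groups $\rho_p(U_p)$ and $\rho_p(V_p)$, so $\rho_p$ is a character. A non-trivial character is non-trivial on $U_p$ or on $V_p$, and then $a(\rho_p) = 0$. Thus large primes contribute no pairs.
\end{proof}

\subsection{Monodromy at a multiplicative place}

\subsubsection{Normalisations}\label{normalisations}

Suppose, aiming for a contradiction, that some ramified cover has dense division lifts. Apply Lemma \ref{reduction} (2) and Proposition \ref{flat}, and translate by $\gamma$. The branch divisor is now an ample union of torsion cosets, so $A$ is isogenous to a product of elliptic curves. Pull back to such a product as in Lemma \ref{reduction} (1), lifting the sequence of Proposition \ref{flat}. After enlarging $K$ and $L$ we have:
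\begin{itemize}
\item $A = \prod_i E_i^{n_i}$, where the $E_i$ are non-isotrivial and pairwise non-isogenous over $\Kb$.
\item $B$ is a non-empty union of torsion cosets. Each component is pulled back from a single factor $E_i^{n_i}$, since this is true of any homomorphism to an elliptic curve.
\item $L = K((\Gamma_0')^{\dv})$, where $A'/K$ is semistable at every place and has $A$ as a factor, and $\Gamma_0' \subset A'(K)$ is finitely generated.
\item There is a Zariski dense sequence $y_n \in Y(L) \cap \pi^{-1}(\Gamma)$ with $c_n \rightarrow 0$.
\end{itemize}
Choose $C$, $t_0$ and $F$ afresh as in Section \ref{setup}, so that in addition $A'$ extends to an abelian scheme $\cA'$ over $C$, and $\cA'$ and $\Gamma_0'$ are defined over $F$. All conjugates of $y_n$ then lie in $Y(L)$. After passing to a subsequence, $y_n$ is generic.

Pick a factor $E_i^{n_i}$ from which a component of $B$ is pulled back, and a pole $s$ of the $j$-invariant of $E_i$. Write $A = A_1 \times A_2$, where $A_1$ collects the factors with multiplicative reduction at $s$, and $A_2$ those with good reduction. Correspondingly
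$$\Lambda = \Lambda_1 \oplus \Lambda_2, \qquad T = T_1 \times T_2, \qquad B_{t_0} = (B_1 \times T_2) \cup (T_1 \times B_2), \qquad B_1 \neq \emptyset.$$

Let $u_0 \in \pi_1(C(\C),t_0)$ be a loop around $s$. It acts trivially on $\Lambda_2$. On the homology of each elliptic factor of $A_1$ it acts as a non-trivial transvection, which fixes a unique line. The monodromy group of a non-isotrivial elliptic curve has finite index in $\mathrm{SL}_2(\Z)$, so the stabiliser of each of these lines has infinite index. A group is not a finite union of subgroups of infinite index, so some element $g_0$ moves all of the lines. Put
$$v_0 = g_0u_0g_0^{-1}, \qquad u = u_0^{d!}, \qquad v = v_0^{d!}.$$
Using superscripts for invariants, we have
\begin{equation}\label{splitting}
\Lambda_{1,\Q} = \Lambda_{1,\Q}^{u} \oplus \Lambda_{1,\Q}^{v}.
\end{equation}
The invariants of $u_0$ and $v_0$ are the same as those of $u$ and $v$. The operator $u - 1$ maps the second summand isomorphically onto the first, and $v-1$ maps the first isomorphically onto the second.

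\subsubsection{Division points as displaced torsion points}

\begin{lemma}\label{displacement}
There is a $\Q$-linear map $\varepsilon: A(K)_{\Q} \rightarrow \Lambda_{\R}$ with the following property. For each $x \in \Gamma$, the point $\tau(x) := x(t_0) - \varepsilon(c(x)) \in T$ is torsion, and
$$(gx)(t_0) = g\,\tau(x) + \varepsilon(c(x)) \qquad \text{for all } g \in \langle u_0,v_0\rangle.$$
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the $\Q$-vector space of holomorphic sections $w$ of $\Lie \cA$ over $\Ct$ with $\exp w \in \Gamma$. There is an exact sequence of monodromy representations
$$0 \rightarrow \Lambda_{\Q} \rightarrow \mathcal W \rightarrow A(K)_{\Q} \rightarrow 0,$$
with trivial action on the quotient. A multiple of any $\gamma \in A(K)$ extends at $s$ to the identity component of the N\'eron model, and so has a single-valued logarithm near $s$. Thus each class $c$ has a $u_0$-invariant lift $w$, and $g_0w$ is a $v_0$-invariant lift.

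By \eqref{splitting} we can write $w - g_0w = \lambda - \lambda'$, where $\lambda,\lambda' \in \Lambda_{\Q}$ are fixed by $u_0$ and $v_0$ respectively. Then $w - \lambda$ is fixed by both. Choose such lifts $w_c$ linearly in $c$, and put $\varepsilon(c) = w_c(t_0) \in \Lie A_{t_0} = \Lambda_{\R}$. The point $x - \exp w_{c(x)}$ has class zero, so it is torsion, and the formula follows.
\end{proof}

Since $A(K)_{\Q}$ is finite dimensional and $c_n \rightarrow 0$, we have $\varepsilon_n := \varepsilon(c_n) \rightarrow 0$.

\subsubsection{Cylinders and sheets}

Define real tori
$$P = \Lambda^u_{1,\R}/d!\,\Lambda_1^u, \qquad Q = \Lambda^v_{1,\R}/d!\,\Lambda_1^v, \qquad T' = P \times Q \times T_2.$$
Addition gives a finite covering $T' \rightarrow T$, equivariant for $\langle u_0,v_0\rangle$. The element $u_0$ changes only the $P$-coordinate, and $v_0$ only the $Q$-coordinate. Put
$$Y' = T' \times_T Y_{t_0}(\C).$$

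Let $B_1' \subset P \times Q$ be the preimage of $B_1$. It is a finite union of translates of subtori of real codimension $2$, whose tangent spaces are stable under $u$ and $v$. The operator $(u-1)(v-1)$ is invertible on the first summand of \eqref{splitting} and zero on the second. So each tangent space is the sum of its intersections with the two summands. These intersections have equal dimension, since $u - 1$ and $v-1$ inject each into the other, and hence both are hyperplanes. It follows that the projections of $B_1'$ to $P$ and to $Q$ are finite unions of translates of subtori of codimension $1$. Denote their complements by $P^\circ$ and $Q^\circ$.

Fix coordinates on the three tori. By a \textbf{cube} we mean an embedded closed coordinate cube with rational vertices. Fix a cube $Z \subset T_2 \setminus B_2$, which is a point if $A_2 = 0$. For cubes $J \subset Q^\circ$ and $I \subset P^\circ$, we call
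$$P \times J \times Z \qquad \text{and} \qquad I \times Q \times Z$$
a \textbf{$u$-cylinder} and a \textbf{$v$-cylinder}. Over a cylinder, $Y'$ is a covering space of degree $d$. Every loop in the cylinder maps, up to homotopy, to the $d!$-th power of a loop in $T \setminus B_{t_0}$. So this covering is trivial, and we call its components \textbf{sheets}.

Let $M$ be the lattice of holomorphic sections $w$ of $\Lie \cA'$ over $\Ct$ with $\exp w \in \Gamma_0'$. It is an extension of $\Gamma_0'$ by the period lattice of $\cA'$, so $u$ and $v$ act unipotently on it by semistability. Let $G$ be the closure of the image of $\langle u,v\rangle$ in $\GL(M \otimes \widehat{\Z})$. An element acting trivially on $M/NM$ fixes all points of $\exp(\frac1N M)$. As $N$ varies these points generate $L$, and they include all torsion points of $A$. Hence the actions of $\langle u,v\rangle$ on $L$ and on the torsion of $T'$ extend continuously to $G$.

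For a conjugate $y$ of $y_n$ and a lift $\tau' \in T'$ of $\tau(\pi(y))$, Lemma \ref{displacement} now gives a locally constant map
$$\eta: G \rightarrow Y', \qquad \eta(g) = \big(g\tau' + \varepsilon_n,\ (gy)(t_0)\big).$$
Its $T_2$-coordinate is constant.

\begin{lemma}\label{sheets}
Let $\sigma$ be a sheet over a $u$-cylinder. For all large $n$, and all choices of $y$ and $\tau'$, the set $\eta^{-1}(\sigma)$ is left invariant under $u$. The same holds with $v$ in place of $u$.
\end{lemma}

\begin{proof}
By Lemma \ref{displacement} and the density of torsion points, following the leaves of $\cF_{c_n}$ around the loop $u_0$ induces the map
$$b \longmapsto u_0(b - \varepsilon_n) + \varepsilon_n$$
on $T$. The same formula defines a homeomorphism of $T'$, which preserves the cylinder.

Since $B$ consists of torsion cosets, $\cB$ is a union of leaves of $\cF_0$. The cylinder is compact and $c_n \rightarrow 0$. So for large $n$, the leaves of $\cF_{c_n}$ which start in its image avoid $\cB$ along the loop. Path lifting then gives a homeomorphism $\theta$ of the part of $Y'$ over the cylinder. It permutes the $d$ sheets, so $\theta^{d!}$ preserves each of them. Finally, $gy$ is a continuous lift of a leaf of $\cF_{c_n}$, so $\eta(ug) = \theta^{d!}(\eta(g))$ whenever $\eta(g)$ lies over the cylinder.
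\end{proof}

\begin{lemma}\label{weak}
We can choose $y$ and $\tau'$ for each large $n$ so that the resulting maps $\eta_n$ have the following property. For every $u$-cylinder $P \times J \times Z$, the indicator function of the set of $g$ with $\eta_n(g)$ over this cylinder converges weakly in $L^2(G)$ to the constant $\vol(J)$. The analogous statement holds for $v$-cylinders.
\end{lemma}

\begin{proof}
Enumerate the non-zero characters $\xi_i: T' \rightarrow \R/\Z$, and let $N_i \subset T$ be the image of $\ker \xi_i$, a closed set of measure zero. By Proposition \ref{equidistribution} and $\varepsilon_n \rightarrow 0$, the points $\tau(\pi(y))$ equidistribute in $T$ as $y$ runs over the conjugates of $y_n$. Hence the average over these conjugates of
\begin{equation}\label{weighted}
\sum_i 2^{-i}\,\mathbf 1_{N_i}\big(\tau(\pi(y))\big)
\end{equation}
tends to zero. The proportion of conjugates for which $\pi(y)(t_0)$ has $T_2$-coordinate in $Z$ tends to $\vol(Z) > 0$, and these conjugates form a union of $G$-orbits. Choose $y$ in one of these orbits on which the average of \eqref{weighted} is smallest, and let $\tau_n'$ be any lift. Then the $T_2$-coordinate of $\eta_n$ lies in $Z$, and
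\begin{equation}\label{null}
\vol\{g \in G : \xi(g\tau_n') = 0\} \longrightarrow 0 \qquad \text{for every character } \xi \neq 0.
\end{equation}

Let $\chi$ be a non-zero character of $Q$, viewed as a character of $T'$, and let $\phi$ be a locally constant function on $G$. Choose $N \geq 1$ such that $\phi$ is left invariant under $v^N$. The character $\xi = N\chi \circ (v-1)$ is non-zero, because $v - 1$ maps $P$ onto $Q$. For $a \in \Z$ we have
$$\chi(v^{aN}g\tau_n') = \chi(g\tau_n') + a\,\xi(g\tau_n').$$
Averaging over $a$ and using \eqref{null} gives
$$\left|\int_G \phi(g)\,e^{2\pi i\chi(g\tau_n' + \varepsilon_n)}\,dg\right| \leq \|\phi\|_\infty \cdot \vol\{g : \xi(g\tau_n') = 0\} \longrightarrow 0.$$
By Weyl's criterion, the $Q$-coordinate of $\eta_n$ equidistributes on every non-empty compact open subset of $G$. This is the claim for $u$-cylinders, and the other case is symmetric.
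\end{proof}

\subsection{Gluing the sheets}

\begin{theorem}\label{curve theorem}
Over the function field of a curve over $\Qb$, no ramified cover of a traceless abelian variety has dense division lifts.
\end{theorem}

\begin{proof}
Suppose otherwise, and keep the notation above. For each sheet $\sigma$ over a cylinder, let $f_{n,\sigma}$ be the indicator function of $\eta_n^{-1}(\sigma)$. There are countably many sheets. After passing to a subsequence, each $f_{n,\sigma}$ therefore converges weakly to some $f_\sigma \geq 0$. These limits have two properties.
\begin{enumerate}
\item The sum of $f_\sigma$ over the sheets of a fixed cylinder is almost everywhere a positive constant. This is Lemma \ref{weak}.
\item If a sheet $\sigma$ over a $u$-cylinder is disjoint from a sheet $\sigma'$ over a $v$-cylinder, then $f_\sigma f_{\sigma'} = 0$ almost everywhere. Indeed $f_{n,\sigma}f_{n,\sigma'} = 0$, and Lemma \ref{sheets} allows us to apply Proposition \ref{compactness}.
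\end{enumerate}
Fix $g \in G$ at which all of these identities hold. By (1), over each cylinder we can choose a sheet with $f_\sigma(g) > 0$. Denote the chosen sheets by $\sigma_J$ and $\sigma_I'$, and view them as sections.

By (2), every $\sigma_J$ meets every $\sigma_I'$. So they agree over the connected set $I \times J \times Z$. If $J$ and $J^*$ overlap, then $\sigma_J$ and $\sigma_{J^*}$ agree over $I \times (J \cap J^*) \times Z$. Since $P$ is connected, they agree over $P \times (J \cap J^*) \times Z$. The same argument applies to two $v$-cylinders. Thus, for $z \in Z$, the chosen sheets glue to a continuous section of $Y'$ over $W \times \{z\}$, where
$$W = (P \times Q^\circ) \cup (P^\circ \times Q).$$

The complement of $W$ in $P \times Q$ is a finite union of translates of subtori of real codimension $2$. Hence $\pi_1(W)$ surjects onto $\pi_1((P \times Q) \setminus B_1')$. The image of the latter group in $\pi_1(T_1 \setminus B_1)$ contains
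$$\Pi := \ker\big(\pi_1(T_1 \setminus B_1) \rightarrow \pi_1(T_1)\big).$$
So $\Pi$ fixes a point in a fibre of the covering of $T \setminus B_{t_0}$ defined by $Y_{t_0}$. But $\Pi$ is normal in
$$\pi_1(T \setminus B_{t_0}) = \pi_1(T_1 \setminus B_1) \times \pi_1(T_2 \setminus B_2),$$
and this group acts transitively on the fibre because $Y_{t_0}$ is irreducible. Therefore $\Pi$ acts trivially. It contains all small loops around $B_1$, so the normal variety $Y_{t_0}$ is unramified over the general points of $B_1 \times T_2$. This is a contradiction, since $B_1 \times T_2$ is a non-empty part of the branch divisor.
\end{proof}

\subsection{General function fields}\label{general fields}

We return to an arbitrary algebraically closed field $k$ of characteristic zero and an arbitrary function field $K/k$.

\begin{theorem}\label{general theorem}
Let $\pi: Y \rightarrow A$ be a ramified cover of a traceless abelian variety over $K$. Let $\Gamma \subset A(\Kb)$ have finite rank and let $L$ be a division field. Then $\Gamma \cap \pi(Y(L))$ lies in a finite union of proper cosets.
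\end{theorem}

\begin{proof}
By (F2) it is enough to show that $\Sigma = \Gamma \cap \pi(Y(L))$ is not Zariski dense. Suppose that it is. After enlarging $K$, $\Gamma$ and $L$, we have $\Gamma = \Gamma_0^{\dv}$ and $L = K((\Gamma_0')^{\dv})$ for finitely generated groups $\Gamma_0 \subset A(K)$ and $\Gamma_0' \subset A'(K)$, and all endomorphisms of $A$ are defined over $K$.

Spread out these data. We obtain a smooth morphism $S \rightarrow R$ of smooth $\Qb$-varieties with geometrically irreducible fibres, an embedding $\Qb(R) \subset k$ with $K = k(S \times_R k)$, and models $\cY \rightarrow \cA$ and $\cA'$ over $S$ to which the given sections and endomorphisms extend. After shrinking, every fibre of $\cY \rightarrow \cA$ over $S$ is a ramified cover, and $S(\C) \rightarrow R(\C)$ is a topological fibre bundle.

Choose $s \in S(\Qb)$ as in Lemma \ref{specialisation}, with image $r \in R(\Qb)$. Let $C \subset S_r$ be a smooth irreducible curve through $s$ such that $\pi_1(C(\C))$ surjects onto $\pi_1(S_r(\C))$. If $\dim S_r \geq 2$, a general intersection of quadrics through $s$ will do, by the Lefschetz theorem for quasi-projective varieties \cite{GM}.

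The generic fibre of $\cA|_C$ is traceless. Indeed, by the theorem of the fixed part \cite[Section 4]{Del}, tracelessness is equivalent to the absence of non-zero homology classes of degree one with finite monodromy orbit. This condition is the same on all fibres of $S(\C) \rightarrow R(\C)$, and it passes from $S_r$ to $C$.

Choose a place of $k$ over $\Qb$ which is centred at $r$ and has residue field $\Qb$. Since $S \rightarrow R$ is smooth, it extends to a place of $K$ with residue field $\Qb(S_r)$. Since $S_r$ is smooth, we can compose this with a place centred at $C$ with residue field $\Qb(C)$. Extend the composite to $\Kb$. The field $L$ is generated by points of finite \'etale $S$-schemes, so its residue field is generated by their reductions. It is therefore a division field $L_C$ over $\Qb(C)$.

By properness, points of $Y(L)$ reduce to $L_C$-points of $\cY|_C$. The reduction of $\Sigma$ lies in a group of finite rank. It is Zariski dense, because its further specialisation to $s$ is dense by Lemma \ref{specialisation}. Thus the generic fibre of $\cY|_C \rightarrow \cA|_C$ has dense division lifts, contradicting Theorem \ref{curve theorem}.
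\end{proof}

In the next two statements $A$, $\Gamma$ and $L$ are as in Theorem \ref{general theorem}.

\begin{corollary}\label{structure}
Let $\pi: Y \rightarrow A$ be a finite morphism, and let $X$ be an irreducible component of the Zariski closure of $Y(L) \cap \pi^{-1}(\Gamma)$ in $Y_{\Kb}$. The normalisation of $X$ is an abelian variety.
\end{corollary}

\begin{proof}
By (F2), $\pi(X)$ is a coset. After extending $K$ and translating, the normalisation of $X$ is a cover of a traceless abelian variety. It has a dense set of points over a division field which map into a group of finite rank. By Theorem \ref{general theorem} the cover is \'etale, so it is an abelian variety by the Serre--Lang theorem.
\end{proof}

\begin{corollary}\label{hilbert}
Let $\pi: Y \rightarrow A$ be a cover whose pullback under $[m]$ is geometrically irreducible for all $m \geq 1$, and suppose $\Gamma \subset A(L)$. Then $\pi^{-1}(x)$ is irreducible over $L$ for all $x \in \Gamma$ outside a finite union of proper cosets.
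\end{corollary}

\begin{proof}
Enlarge $K$ and $L$ so that the Galois closure $X \rightarrow A$ of $\pi$ is geometrically irreducible. For $x \in \Gamma \setminus B$, let $H \subset \Gal(X/A)$ be a decomposition group of $x$ over $L$. Then $x$ lifts to $(X/H)(L)$. If $\pi^{-1}(x)$ is reducible, $H$ is intransitive on the sheets of $Y$, so $Y \times_A (X/H)$ is reducible. In that case $X/H \rightarrow A$ is ramified, since otherwise some $[m]$ would factor through it over $\Kb$. Apply Theorem \ref{general theorem} to these finitely many covers, and (F2) to $\Gamma \cap B$.
\end{proof}

\section{Geometric examples}\label{examples}

Let $E$ be the Legendre curve $y^2 = x(x-1)(x-t)$ over $K = \Qb(t)$. The first two examples lie on opposite sides of Theorem \ref{classification}.

\begin{example}
Let $Y \rightarrow E$ be the double cover $w^2 = x - 2$. It is branched at the points $\pm\gamma$, where $\gamma = (2,\sqrt{2(2-t)})$. The field of definition of $\gamma$ ramifies at the place of good reduction $t = 2$, so $\gamma$ is not torsion. Hence no translate of the branch divisor is torsion.

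Fix a finite set of places of $K$ and a group $\Gamma \subset E(\Kb)$ of finite rank. By Theorem \ref{classification}, for all but finitely many $z \in \Gamma$ the field $K(z,\sqrt{x(z)-2})$ ramifies at a place outside this set.
\end{example}

\begin{example}
Let $Y \rightarrow E$ be the triple cover $w^3 = x$. It is branched at the origin and at the $2$-torsion point $(0,0)$. For any other torsion point $z$, the function $x(z)$ is a unit above $t \neq 0,1,\infty$. So $x(z)^{1/3}$ is unramified there, and it is a modular function for a finite index subgroup of $\mathrm{SL}_2(\Z)$.

On the other hand, $\C(t)(E_{\mathrm{tors}})$ contains the modular functions for all congruence subgroups. Theorem \ref{general theorem} shows that $x(z)^{1/3}$ is a congruence modular function for only finitely many torsion points $z$.

More generally, let $f$ be a rational function on a traceless abelian variety whose divisor is not divisible by a prime $\ell$, and let $\Gamma$ have finite rank. Then the points $z \in \Gamma$ at which $f(z)$ is an $\ell$-th power in $K(\Gamma)$ are not Zariski dense.
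\end{example}

\begin{example}\label{constant}
Let $Y_0 \rightarrow A_0$ be a ramified cover over $k$, and base change it to $K$. Every torsion point lifts to $Y_0(k) \subset Y_0(K)$. So tracelessness cannot be omitted from Theorem \ref{general theorem}.
\end{example}

\end{document}
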